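\documentclass[11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\Q}{\mathcal Q}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dI}{\delta_{\rm I}}
\DeclareMathOperator{\Per}{Per}

\title[Dimension-free stability of Faber--Krahn]{On the dimension-free sharp stability of the Faber--Krahn inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the sharp quantitative Faber--Krahn inequality holds with one explicit numerical constant in all dimensions. More generally, for the $p$-Laplacian we determine the best stability constant up to a factor independent of both $n$ and $p$. A quadratic estimate with an explicit constant also holds when the gradient is measured in an arbitrary norm.

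The proof has two parts. A level-set argument converts isoperimetric stability into spectral stability with only an absolute loss. We then prove the sharp quantitative isoperimetric inequality with a constant linear in the dimension, which is the optimal growth.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $n\ge2$ and $\Omega$ denotes an open subset of $\R^n$ with $0<|\Omega|<\infty$. We write $\lambda_1(\Omega)$ for the lowest eigenvalue of the Dirichlet Laplacian on $\Omega$. By the theorem of Faber and Krahn, the scale invariant deficit
\[
 \delta_{\rm FK}(\Omega):=|\Omega|^{2/n}\lambda_1(\Omega)-\omega_n^{2/n}\lambda_1(B_1),
 \qquad \omega_n:=|B_1|,
\]
is nonnegative. The stability problem is to bound it from below in terms of the \emph{Fraenkel asymmetry}
\[
 \A(\Omega):=\inf_{y\in\R^n}\frac{|\Omega\mathbin\Delta(y+B_\Omega)|}{|\Omega|},
\]
where $B_\Omega$ is the centered ball of volume $|\Omega|$.

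Bounds of order $\A^4$ and $\A^3$ are due to Fusco--Maggi--Pratelli~\cite{FuMP09} and Brasco--De Philippis~\cite{BD}, respectively. The optimal power was reached by Brasco--De Philippis--Velichkov~\cite{BDV}, who proved
\begin{equation}\label{eq.BDV}
 \A(\Omega)^2\le C_{\rm FK}(n)\,\delta_{\rm FK}(\Omega)
\end{equation}
by a compactness argument. Fusco--Zhang~\cite{FZ} extended this to the $p$-Laplacian, and Allen--Kriventsov--Neumayer~\cite{AKN} obtained control of the eigenfunction as well. Recently, Guerra--Machado--Ramos~\cite{GMR} found a level-set proof of~\eqref{eq.BDV} in which $C_{\rm FK}(n)$ is computable. Their method has since been adapted to the fractional Laplacian by Goldman--Novaga--Ruffini~\cite{GNR} and to fractional capacity by Wang--Liu~\cite{WL}. No value or growth rate for $C_{\rm FK}(n)$ is given in~\cite{GMR}, and effective constants for $p\ne2$ are left open there.

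Our main result is that the constant need not depend on the dimension.

\begin{theorem}\label{thm.FK}
For every $n\ge2$ and every open set $\Omega\subset\R^n$ of finite positive measure,
\[
 \A(\Omega)^2\le 10^{20}\,\delta_{\rm FK}(\Omega).
\]
\end{theorem}

The number $10^{20}$ is not optimized, but it cannot be replaced by a sequence tending to zero as $n\to\infty$; see Section~\ref{sec.optimal}.

Theorem~\ref{thm.FK} is a special case of a more general estimate. Let $1<p<\infty$, let $H$ be a norm on $\R^n$ with dual norm $H^\circ$, and put $K:=\{H^\circ<1\}$. Let $K_\Omega$ be the dilate of $K$ with volume $|\Omega|$, and define $\A_K$ as $\A$, with $K_\Omega$ in place of $B_\Omega$. The first eigenvalue and the torsional rigidity are
\[
 \lambda_{p,H}(\Omega):=\inf_v\frac{\int H(\nabla v)^p\dd x}{\int|v|^p\dd x},
 \qquad
 T_{p,H}(\Omega):=\sup_v\frac{\bigl(\int|v|\dd x\bigr)^p}{\int H(\nabla v)^p\dd x},
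\]
where $v$ ranges over $W^{1,p}_0(\Omega)\setminus\{0\}$. We use the logarithmic Faber--Krahn and Saint-Venant deficits
\[
 d_{\rm FK}(\Omega):=\frac1p\log\frac{\lambda_{p,H}(\Omega)}{\lambda_{p,H}(K_\Omega)},
 \qquad
 d_{\rm SV}(\Omega):=\frac1p\log\frac{T_{p,H}(K_\Omega)}{T_{p,H}(\Omega)}.
\]

\begin{theorem}\label{thm.general}
For every $n\ge2$, $1<p<\infty$ and $\Omega$ as above,
\[
 \A_K(\Omega)^2\le C\min\{d_{\rm FK}(\Omega),d_{\rm SV}(\Omega)\},
 \qquad
 C=\begin{cases}
 10^{20}\,n&\text{for the Euclidean norm},\\
 10^{5}\,n^{17}&\text{for an arbitrary norm}.
 \end{cases}
\]
\end{theorem}

Two distant equal balls have $\A=1$ and $d_{\rm FK}=(\log2)/n$. Hence, for all $n$ and $p$, the best constant in the Euclidean inequality $\A^2\le Cd_{\rm FK}$ lies between $n$ and $10^{20}n$. For a general norm, which may be neither smooth nor strictly convex, we know of no earlier quadratic estimate, even with a non-explicit constant.

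\begin{proof}[Proof of Theorem~\ref{thm.FK}]
Cheeger's inequality gives $\lambda_1(B_1)\ge n^2/4$, and $\omega_n^{2/n}\ge4/n$ because $B_1$ contains a cube of side $2/\sqrt n$. Thus, for $p=2$ and the Euclidean norm,
\[
 \delta_{\rm FK}(\Omega)=\omega_n^{2/n}\lambda_1(B_1)\bigl(e^{2d_{\rm FK}(\Omega)}-1\bigr)\ge n\,d_{\rm FK}(\Omega),
\]
and Theorem~\ref{thm.general} applies.
\end{proof}

Theorem~\ref{thm.general} comes from two independent statements. For a set $E$ of finite perimeter with $0<|E|<\infty$, put
\[
 \Per_H(E):=\int_{\partial^*E}H(\nu_E)\dd\mathcal H^{n-1},
 \qquad
 \dI(E):=\frac{\Per_H(E)}{n|K|^{1/n}|E|^{1-1/n}}-1.
\]
The Wulff inequality says that $\dI\ge0$.

\begin{theorem}[Transfer principle]\label{thm.transfer}
Let $H$ be a norm, and suppose that $\A_K(E)^2\le\Gamma\dI(E)$ for all such $E$. Then, for every $1<p<\infty$ and every $\Omega$,
\[
 \A_K(\Omega)^2\le\bigl(\sqrt{3\Gamma}+40\sqrt n\bigr)^2\min\{d_{\rm FK}(\Omega),d_{\rm SV}(\Omega)\}.
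\]
\end{theorem}

In the Euclidean case a finite $\Gamma$ was first obtained by Fusco--Maggi--Pratelli~\cite{FuMP08}. Figalli--Maggi--Pratelli~\cite[Theorem~1.1]{FiMP} showed that, for every norm, one can take
\begin{equation}\label{eq.FiMP}
 \Gamma=\biggl(\frac{181\,n^7}{(2-2^{1-1/n})^{3/2}}\biggr)^2\le181^2\,n^{17}.
\end{equation}
For the Euclidean perimeter we lower the exponent $17$ to its optimal value.

\begin{theorem}\label{thm.iso}
Let $H$ be the Euclidean norm and $n\ge2$. Every set $E\subset\R^n$ of finite perimeter with $0<|E|<\infty$ satisfies
\[
 \A(E)^2\le10^{19}\,n\,\dI(E).
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm.general}]
Insert Theorem~\ref{thm.iso} or~\eqref{eq.FiMP} into Theorem~\ref{thm.transfer}, and note that $(\sqrt{3\cdot10^{19}}+40)^2<10^{20}$ and $(181\sqrt3+40\cdot2^{-8})^2<10^5$.
\end{proof}

For Theorem~\ref{thm.transfer} we adopt the central idea of~\cite{GMR}, which is to differentiate the asymmetry of the level sets with respect to their volume radius. There the derivative is bounded through the strong isoperimetric inequality of Fusco--Julin~\cite{FJ}, in the form given by Hensel--Laux~\cite{HL}, and this requires confined sets. We instead apply the ordinary Wulff inequality to the intersection of a level set with a copy of $K$. A bound in the opposite direction that also avoids~\cite{FJ} appears in~\cite[Lemma~4.1]{WL}. We also have to give up the Kohler--Jobin inequality used in~\cite{BDV,GMR}, since it would cost a factor $n$. It is replaced by a one-dimensional identity, obtained by matching each level with a level of the eigenfunction of the ball, in the tradition of Kohler--Jobin and Chiti.

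For Theorem~\ref{thm.iso} we follow the plan devised by Dolbeault--Esteban--Figalli--Frank--Loss~\cite{DEFFL} for the Sobolev inequality; see also Zhou--Zou~\cite{ZZ} on the dimensional dependence in that problem. One proves the estimate in a neighborhood of the optimizers whose size does not depend on $n$, treating small and large deviations separately. One then reaches this neighborhood by a continuous symmetrization, an idea that goes back to Christ~\cite{Ch}. As in~\cite{FJ}, we write the deficit as a tilt term minus a potential term, and the gain comes from the spectral gap used by Fuglede~\cite{Fu}. The difficulty is that the boundary is not a graph and that the area grows only linearly in the slope. We handle it by a calibration which, unlike the radial one in~\cite{HL}, is built from a Poisson equation on the sphere depending on the set.

Section~2 proves the transfer principle. Section~3 establishes the isoperimetric estimate near the ball, and Section~4 extends it to all sets. Section~5 discusses optimality and other eigenvalues.

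\section*{LLM Usage}
The proofs and the text of this manuscript were produced by a large language model. They have not been refereed.

\section{Preliminaries and the level-set proof of the transfer principle}

Fix $H$ and $p$, and let $p'=p/(p-1)$. We refer to~\cite{Ma} for sets of finite perimeter and the coarea formula, and we abbreviate $\mathrm d\rho^n=n\rho^{n-1}\dd\rho$.

Call $v\not\equiv0$ \emph{admissible} if it is nonnegative, continuous, compactly supported and piecewise affine, with $\nabla v\ne0$ a.e.\ on $\{v>0\}$. Every nonnegative function in $W_0^{1,p}(\Omega)$ is a limit of admissible functions $v_j$ supported in $\Omega$ with $|\Omega\setminus\{v_j>0\}|\to0$. Indeed, approximate it by a nonnegative test function that is positive on a large compact set, interpolate on a fine triangulation, and perturb the positive nodal values to make them distinct. By this approximation and scaling, Theorem~\ref{thm.transfer} reduces to the bound
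\begin{equation}\label{eq.goal}
 \A_K(\{v>0\})\le\bigl(\sqrt{3\Gamma}+40\sqrt n\bigr)\sqrt\delta
\end{equation}
for admissible $v$ with $|\{v>0\}|=|K|$, where $\delta$ is defined by either
\begin{equation}\label{eq.delta}
 e^{p\delta}=\frac{\int H(\nabla v)^p}{\lambda_{p,H}(K)\int v^p}
 \qquad\text{or}\qquad
 e^{p\delta}=\frac{T_{p,H}(K)\int H(\nabla v)^p}{(\int v)^p}.
\end{equation}

Fix such a $v$. The function $\mu(\tau)=|\{v>\tau\}|$ is continuous on $[0,\max v]$, and it is smooth with $\mu'<0$ between consecutive nodal values. Set
\[
 \varrho(x):=\bigl(\mu(v(x))/|K|\bigr)^{1/n},\qquad E_\rho:=\{\varrho<\rho\}\quad(0<\rho\le1).
\]
Then $|E_\rho|=|K|\rho^n$, $E_1=\{v>0\}$, and $v=v^*(\varrho)$, where $v^*$ is decreasing and absolutely continuous with $v^*(1)=0$. All radii except the finitely many that correspond to nodal values are called \emph{regular}. For regular $\rho$, the coarea formula shows that
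\[
 \E_\rho f:=\frac1{n|K|\rho^{n-1}}\int_{\partial E_\rho}\frac{f}{|\nabla\varrho|}\dd\mathcal H^{n-1}
\]
is the mean of $f$ for a probability measure. Put
\[
 X:=H(\nabla\varrho),\qquad Z(\rho):=(\E_\rho X^p)^{-1/(p-1)}.
\]
The Wulff and H\"older inequalities give
\begin{equation}\label{eq.Ziso}
 1\le1+\dI(E_\rho)=\E_\rho X\le Z(\rho)^{-1/p'},
\end{equation}
so that $0<Z\le1$. By the coarea formula again,
\begin{equation}\label{eq.energy}
 \int H(\nabla v)^p\dd x=|K|\int_0^1|(v^*)'|^pZ^{1-p}\dd\rho^n.
\end{equation}
For the Laplacian, $1/Z-1$ equals $(D_H+D_I)/\Per(B_\rho)^2$ in the notation of~\cite{GMR}.

\subsection{The variation of the asymmetry}
The growth of the asymmetry is governed by
\[
 \Theta(\rho):=\min\{1,\E_\rho(X-1)_+\}.
\]

\begin{lemma}\label{lem.variation}
For every $\rho_*\in(0,1)$,
\[
 \A_K(E_1)\le\A_K(E_{\rho_*})+2n\int_{\rho_*}^1\Theta(\rho)\,\frac{\mathrm d\rho}\rho.
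\]
\end{lemma}

\begin{proof}
Fix $y\in\R^n$ and let $f=\max\{\varrho,H^\circ(\cdot-y)\}$, so that $\{f<\rho\}=E_\rho\cap(y+\rho K)$. The volume $I(\rho)$ of this set is nondecreasing and Lipschitz in $\rho$, and $I(\rho)\le|K|\rho^n$. The Wulff inequality therefore gives $\Per_H(\{f<\rho\})\ge nI(\rho)/\rho$.

Let $[\rho_1,\rho_2]$ consist of regular radii. At almost every point of $\{\rho_1<f<\rho_2\}$, either $H(\nabla f)=1$, or $f=\varrho$ and $H(\nabla f)=X$. Hence
\[
 \int_{\rho_1}^{\rho_2}\frac{nI(\rho)}\rho\dd\rho
 \le\int_{\{\rho_1<f<\rho_2\}}H(\nabla f)\dd x
 \le I(\rho_2)-I(\rho_1)+|K|\int_{\rho_1}^{\rho_2}\E_\rho(X-1)_+\dd\rho^n.
\]
It follows that $nI/\rho-I'\le n|K|\rho^{n-1}\E_\rho(X-1)_+$ a.e. Since $I'\ge0$, the left-hand side is also at most $n|K|\rho^{n-1}$. Consequently
\[
 \frac{\mathrm d}{\mathrm d\rho}\,\frac{|E_\rho\mathbin\Delta(y+\rho K)|}{|E_\rho|}
 =-2\,\frac{\mathrm d}{\mathrm d\rho}\,\frac{I(\rho)}{|K|\rho^n}
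 \le\frac{2n}\rho\,\Theta(\rho).
\]
Integrate over $(\rho_*,1)$ and take the infimum in $y$.
\end{proof}

\begin{lemma}\label{lem.moment}
At every regular radius, $\Theta\le2(1-Z)+3\sqrt{(1-Z)/p}$.
\end{lemma}

\begin{proof}
We may assume $Z\ge1/2$. Let $\varepsilon=1-Z^{1/p'}$ and $Y=(1-\varepsilon)X$. Then $\E_\rho Y^p=1$ and $1-\varepsilon\le\E_\rho Y\le1$, so $a:=\E_\rho(Y-1)_+\le1$. With $\eta(x)=(1+x)\log(1+x)-x$, a comparison of second derivatives gives
\[
 Y^p-1-p(Y-1)\ge p(p-1)\,\eta\bigl((Y-1)_+\bigr).
\]
Taking means and using Jensen's inequality, we find
\[
 \frac{a^2}4\le\eta(a)\le\frac{\varepsilon}{p-1}\le\frac{\log(1/Z)}p\le\frac{2(1-Z)}p.
\]
Finally, $(1-\varepsilon)(X-1)_+\le(Y-1)_++\varepsilon$. Thus $\Theta\le(1-\varepsilon)\Theta+\varepsilon\le a+2\varepsilon$, and $\varepsilon\le1-Z$.
\end{proof}

\subsection{The deficit as an average over the levels}
We now use the variable $t=\log\rho\in(-\infty,0]$, keep the same names for functions of $\rho$, and denote $t$-derivatives by a dot.

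\begin{proposition}\label{prop.weight}
For either choice of $\delta$ in~\eqref{eq.delta} there is a continuous $\kappa:(-\infty,0]\to[1,\infty)$ such that, with $\Pi(t):=\exp\bigl(-p'\int_t^0\kappa\bigr)$,
\begin{align}
 \int_{-\infty}^0(1-Z)\,\dot\Pi&\le1-e^{-p'\delta},\label{eq.wa}\\
 \int_t^0\frac1\kappa&\le\int_t^0(1-Z)+\frac{ep}n\,e^{-p't}\qquad\text{for all }t\le0.\label{eq.wb}
\end{align}
\end{proposition}

\begin{proof}
\emph{Torsion.} Integration by parts, H\"older's inequality and~\eqref{eq.energy} give
\[
 \int v=|K|\int_0^1\frac\rho n|(v^*)'|\dd\rho^n
 \le\Bigl(\int H(\nabla v)^p\Bigr)^{1/p}\Bigl(|K|\int_0^1\Bigl(\frac\rho n\Bigr)^{p'}Z\dd\rho^n\Bigr)^{1/p'}.
\]
The function $(1-(H^\circ)^{p'})_+$ is a competitor for $T_{p,H}(K)$ and gives equality, with $Z\equiv1$. Hence $e^{-p'\delta}\le\int_0^1Z\dd\rho^{n+p'}$, which is~\eqref{eq.wa} for $\kappa=1+n/p'$. Also $|t|/\kappa\le p'|t|/n\le e^{-p't}/n$, which gives~\eqref{eq.wb}.

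\emph{Eigenvalue.} Define
\[
 \Lambda_Z:=\inf_f\frac{\int_0^1|f'|^pZ^{1-p}\dd\rho^n}{\int_0^1|f|^p\dd\rho^n},
\]
over nonzero locally absolutely continuous $f$ on $(0,1]$ with finite numerator and $f(1)=0$. Let $\Lambda_1\le\Lambda_Z$ be the same quantity with $Z$ replaced by $1$. Testing with $f(H^\circ)$ shows $\lambda_{p,H}(K)\le\Lambda_1$, so~\eqref{eq.energy} gives $\Lambda_Z\le e^{p\delta}\Lambda_1$. Moreover $\Lambda_1\ge(n/p)^p$, by H\"older's inequality applied to $\int|f|^p\dd\rho^n\le\frac pn\int|f|^{p-1}|f'|\dd\rho^n$.

Since $Z\le1$, Rellich's theorem for radial functions yields a minimizer $f$. Replacing it by $\int_\rho^1|f'|$, we take it nonnegative and nonincreasing. The variations $\int_\rho^1Z\xi$, with $\xi$ bounded and compactly supported, give
\[
 -f'=Z\Bigl(\frac{\Lambda_Z\,\rho}n\Bigr)^{1/(p-1)}\bar f,
 \qquad
 \bar f(\rho):=\Bigl(\rho^{-n}\int_0^\rho f(r)^{p-1}\dd r^n\Bigr)^{1/(p-1)}.
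\]
In particular $f$ is strictly decreasing. It is also bounded: monotonicity gives $f\le C\rho^{-n/p}$, and the equation improves any bound $f\le C\rho^{-a}$ with $0<a\le n/p$ to $f\le C'\rho^{-(a-1)_+}$. Therefore $\zeta:=f/\bar f$ takes values in $[0,1)$, vanishes at $t=0$, and tends to $1$ as $t\to-\infty$. Differentiating, we obtain
\begin{equation}\label{eq.riccati}
 \dot\zeta=h(\zeta)-sZ,\qquad
 h(\zeta):=\frac n{p-1}(\zeta-\zeta^p)\ge0,\qquad
 s(t):=\Bigl(\frac{\Lambda_Z}n\Bigr)^{1/(p-1)}e^{p't}.
\end{equation}

Let $\zeta_1,s_1$ be the corresponding functions for $Z\equiv1$. Then $\ddot\zeta_1=h'(\zeta_1)\dot\zeta_1-p's_1$. If $\dot\zeta_1\ge0$ at some time, this equation forces $\dot\zeta_1>0$ at all earlier times, which contradicts $\zeta_1<1=\zeta_1(-\infty)$. Thus $\dot\zeta_1<0$, and $S(\zeta_1(t)):=s_1(t)$ defines $S\in C^1([0,1))$ with
\[
 S>h,\qquad S(1^-)=0,\qquad S'=-\frac{p'S}{S-h}.
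\]
Now set
\[
 \kappa:=\frac{S(\zeta)}{S(\zeta)-h(\zeta)}\ge1,\qquad\chi:=\frac{S(\zeta)}s.
\]
Since $\kappa h(\zeta)/s=(\kappa-1)\chi$, equation~\eqref{eq.riccati} becomes $\dot\chi=p'\kappa(Z-\chi)$. Equivalently, the derivative of $\Pi(1-\chi)$ is $(1-Z)\dot\Pi$. As $\Pi\le e^{p't}$, both $\Pi$ and $\Pi\chi\le S(\zeta)/s(0)$ tend to zero at $-\infty$. We arrive at the identity
\[
 \Pi(t)\bigl(1-\chi(t)\bigr)=\int_{-\infty}^t(1-Z)\,\dot\Pi.
\]
At $t=0$ it gives~\eqref{eq.wa}, because $\chi(0)=(\Lambda_1/\Lambda_Z)^{1/(p-1)}\ge e^{-p'\delta}$. It also shows that $\chi\le1$, whence
\[
 \frac1\kappa=1-\frac{h(\zeta)}{S(\zeta)}\le1-\frac{h(\zeta)}s=1-Z-\frac{\dot\zeta}s.
\]
To deduce~\eqref{eq.wb}, note that $-\int_t^0\dot\zeta/s=\zeta(t)/s(t)-p'\int_t^0\zeta/s\le1/s(t)$, and that $s(0)\ge np^{-p'}\ge n/(ep)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.transfer}]
We prove~\eqref{eq.goal}. Inequality~\eqref{eq.wa} implies $\delta\ge0$ and stays true when $\delta$ is increased. Since also $\A_K\le2$, we may assume $0<n\delta\le1/4$.

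Put $\vartheta=e^{-p'\delta}$ and define $t_0$ by $\Pi(t_0)=\vartheta/(1+\vartheta)$. If $Z<\vartheta^2$ a.e.\ on $(t_0,0)$, the left-hand side of~\eqref{eq.wa} would exceed $(1-\vartheta^2)/(1+\vartheta)=1-\vartheta$. So there is a regular radius $\rho_*>e^{t_0}$ at which $Z\ge\vartheta^2$. By~\eqref{eq.Ziso}, $\dI(E_{\rho_*})\le e^{2\delta}-1\le3\delta$, and Lemma~\ref{lem.variation} gives
\[
 \A_K(E_1)\le\sqrt{3\Gamma\delta}+2nJ,\qquad J:=\int_{t_0}^0\Theta\dd t.
\]

If $\vartheta\le1/2$, then $e^{p't_0}\ge\Pi(t_0)\ge\vartheta^2$, and so $J\le|t_0|\le2\delta$.

If $\vartheta>1/2$, then $e^{p't_0}\ge\Pi(t_0)\ge1/3$ and $\dot\Pi\ge p'\kappa/3$ on $(t_0,0)$. Proposition~\ref{prop.weight} yields
\[
 \int_{t_0}^0(1-Z)\le\int_{t_0}^0\kappa(1-Z)\le3\delta,
 \qquad
 \int_{t_0}^0\frac1\kappa\le3\delta+\frac{3ep}n\le\frac{9p}n.
\]
By Lemma~\ref{lem.moment} and the Cauchy--Schwarz inequality, $J\le6\delta+3\sqrt{27\delta/n}$.

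In both cases $2nJ\le12n\delta+6\sqrt{27n\delta}\le40\sqrt{n\delta}$.
\end{proof}

\section{Sharp quantitative isoperimetric inequality near the ball}

In this section and the next the norm is Euclidean. Assume $n\ge4$ and put
\[
 m:=n-1,\qquad q:=\frac{2n}m=2+\frac2m\le\frac83,\qquad b:=\frac54.
\]
We describe a point $x$ by $\theta=x/|x|$ and $w=|x|^{m/2}$, so that $|x|^m=w^2$ and $|x|^n=w^q$. Let $\sigma$ be the uniform probability measure on $\mathbb S^m$; norms on the sphere refer to $\sigma$. With $\gamma(w):=\min\{4,w^{-2}\}\mathbf 1_{\{w<b\}}$, define $\psi,g,Q$ on $[0,\infty)$ by
\[
 \psi'=\gamma,\qquad g'=w^2\gamma,\qquad Q'=q\,w^{q-1}\psi,\qquad\psi(1)=g(1)=Q(1)=0.
\]
On $[1/2,b]$ we have $\psi=1-1/w$ and $g=w-1$. The function $\psi$ increases from $-3$ to $1/5$, the function $g$ increases from $-2/3$ to $1/4$, and both are constant on $[b,\infty)$.

Write $\Psi(x)=\psi(|x|^{m/2})$. For $|E|=\omega_n$ we measure the distance from the unit balls by
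\[
 \Q(E):=\inf_y\frac1{\omega_n}\int_{E\mathbin\Delta B_1(y)}|\Psi(x-y)|\dd x
 =\inf_y\frac1{\omega_n}\Bigl(\int_E\Psi(x-y)\dd x-\int_{B_1}\Psi\dd x\Bigr).
\]
This functional is continuous in $L^1$, and
\begin{equation}\label{eq.AQ}
 \A(E)^2\le22\,\Q(E).
\end{equation}
Indeed, $|\psi|\ge1-w\ge(1-w^q)/q$ for $w\le1$. A subset of $B_1$ of volume $a\omega_n$ therefore contributes at least $a^2/(2q)$ to the normalized integral, and $|B_1(y)\setminus E|\ge\omega_n\A(E)/2$.

\begin{proposition}\label{prop.local}
Let $n\ge4$, and let $E$ have finite perimeter, $|E|=\omega_n$ and $\Q(E)<2\cdot10^{-17}$. Then $\Q(E)\le20\,n\,\dI(E)$.
\end{proposition}

\subsection{Two auxiliary lemmas}
Let $M:=10^6$ and
\begin{gather*}
 \ell(w):=\frac m2\bigl(w^{2/m}-1\bigr),\qquad
 U(w):=m\Bigl(\frac mn\,w^q+\frac1n-w^2\Bigr),\qquad G(w):=(w-b)_+,\\
 W:=U+\frac Q{18}-2G^2\ell(MG).
\end{gather*}
Note that $U(1)=0$, that $U'=2m(w^{q-1}-w)=4w\ell(w)$, and that $\log w\le\ell(w)\le w-1$.

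\begin{lemma}\label{lem.calculus}
The following estimates hold.
\begin{enumerate}
\item $|(g^2)'|\le4|Q'|$, $\ |g'-w^{q-1}|\le3|Q'|$ and $(G^q)'\le5|Q'|$ a.e.\ on $(0,\infty)$.
\item $W\le\frac52g^2$ on $[0,b]$.
\item $\frac32g'-W'\le2mw$ on $(0,b)$.
\item $\int_b^\infty(W')_+\le\frac1{32}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We repeatedly use $g'\le\min\{1,2w\}^2\le(2w)^{q-1}\le\frac{10}3w^{q-1}$.

(1) The first bound follows from $|g|\le|\psi|$ on $(0,1)$ and from $(g^2)'=2w\psi$ on $(1,b)$. For the second it suffices to show $|g'w^{1-q}-1|\le5|\psi|$. On $(0,1/2)$ the left-hand side is at most $7/3$, while $|\psi|\ge1$. On $(1/2,b)$ it is at most $|w^{-2}-1|\le3|\psi|$. On $(b,\infty)$ it equals $1=5\psi$. The third bound also follows from $5\psi=1$ on $(b,\infty)$.

(2) It is enough to prove $U\le\frac73g^2$ and $Q\le3g^2$. On $[1,b]$ we have $U'\le4w(w-1)$ and $Q'\le\frac{10}3(w-1)$, so $U\le2g^2+\frac43g^3\le\frac73g^2$ and $Q\le\frac53g^2$. On $[0,1]$ we have $|U'|\le4w\log(1/w)\le4(1-w)$. This gives $U\le2g^2$ on $[1/2,1]$. On $[0,1/2]$, where $g=-\frac23(1-2w^3)$, it gives
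\[
 U\le1-w^2+2w^2\log w\le1-2w^2\le(1-2w^3)^2=\tfrac94g^2.
\]
Finally, on $[0,1]$ we have $|\psi|\le1/w-1$, and $|g|\ge\frac23(1-w)$ by convexity. Hence $Q\le\frac q2(1-w)^2\le3g^2$ there.

(3) Since $m\ge3$ and $q\psi\ge-8$, we have $2mw+W'=(2m+q\psi/18)\,w^{q-1}\ge5w^{q-1}\ge\frac32g'$.

(4) Write $w=b+s$ with $s>0$. Since $\ell$ is increasing,
\[
 W'\le4w\ell(w)+\frac q{90}\,w^{1+2/m}-4s\,\ell(Ms).
\]
We use $\ell(Ms)=\ell(w)+w^{2/m}\ell(Ms/w)$, together with $\ell(w)\le w^{2/m}\log w$ and $\ell\ge\log$, to get
\[
 w^{-2/m}W'\le5\log w+\frac q{90}\,w-4s\log\frac{Ms}w.
\]
The inequality $x\log x\ge9x-e^8$ gives $s\log(Ms/w)\ge9s-e^8w/M$. Moreover $5\log w\le1.12+4s$ and $q/90+4e^8/M\le0.05$. Therefore $w^{-2/m}W'\le1.2-30s$. So $W'$ can be positive only for $s<0.04$, where $w^{2/m}\le1.29$, and $\int_b^\infty(W')_+\le1.29\cdot0.024<1/32$.
\end{proof}

\begin{lemma}\label{lem.poisson}
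Let $F$ have mean zero on $\mathbb S^m$, with $\|F\|_\infty\le3/4$ and $\|F\|_2\le10^{-8}$. Then the solutions $\phi\in W^{2,2}\cap C^1(\mathbb S^m)$ of $\Delta\phi=F$ satisfy $|\nabla\phi|\le1/7$.
\end{lemma}

\begin{proof}
Let $c(t)$ be the $\sigma$-measure of a cap of geodesic radius $t$. Up to a constant,
\[
 \phi(\theta)=\int N\bigl(\operatorname{dist}(\theta,\theta')\bigr)F(\theta')\dd\sigma(\theta'),\qquad N'=\frac{1-c}{c'}.
\]
The function $N'$ is nonincreasing, because $c'$ is proportional to the log-concave function $\sin^{m-1}t$. Fix $\theta$, and let $f(t)$ be the root mean square of $F$ over the geodesic sphere of radius $t$ about $\theta$. A coordinate function on $\mathbb S^{m-1}$ has mean square $1/m$. Differentiating under the integral and applying the Cauchy--Schwarz inequality on each geodesic sphere, we get
\[
 |\nabla\phi(\theta)|\le m^{-1/2}\int_0^\pi N'f\dd c.
\]
Define $t_1$ by $c(t_1)=e^{-15}/2$. Then $f\le3/4$ and $\int f\dd c\le\|F\|_2\le\frac34c(t_1)$. By the monotonicity of $N'$,
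\[
 \int_0^\pi N'f\dd c\le\frac34\int_0^{t_1}N'\dd c\le\frac34\,t_1.
\]
Since $c(t)/t^m$ is nonincreasing and $c(\pi/2)=1/2$, we have $t_1\le\frac\pi2e^{-15/m}$. Finally $m^{-1/2}e^{-15/m}\le(30e)^{-1/2}<1/9$ for every $m$, so $|\nabla\phi|\le\pi/24<1/7$.
\end{proof}

\subsection{The local estimate}

\begin{proof}[Proof of Proposition~\ref{prop.local}]
By approximation in volume and perimeter~\cite[Chapter~13]{Ma} and scaling, we may assume that $E$ is a bounded open set with polyhedral boundary. The infimum defining $\Q:=\Q(E)$ is then attained, and we translate $E$ so that it is attained at $y=0$.

\emph{Step 1: decomposition along rays.}
For a.e.\ $\theta$, the slice $E_\theta=\{w>0:w^{2/m}\theta\in E\}$ has the form
\[
 E_\theta=(0,w_*)\setminus\bigcup_i[\alpha_i,\beta_i],\qquad0\le\alpha_1<\beta_1<\alpha_2<\dots<w_*,
\]
with finitely many gaps, possibly none. We set $w_*=0$ if the slice is empty. For $f$ locally absolutely continuous on $[0,\infty)$, define
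\[
 [f](\theta):=f(0)+\int_{E_\theta}f'=f(w_*)-\sum_i\bigl(f(\beta_i)-f(\alpha_i)\bigr),
 \qquad\langle f\rangle:=\int[f]\dd\sigma.
\]
Polar coordinates give $\langle w^q\rangle=1$ and $\langle Q\rangle=\Q$. In particular $\langle U\rangle=m(1-\langle w^2\rangle)$.

Let $\Sigma$ be the surface measure on $\partial E$ divided by $n\omega_n$, let $\nu$ be the outer normal, and let $\nu_r=\nu\cdot\theta$. The area formula for the radial projection reads
\begin{equation}\label{eq.area}
 \int\varphi\,|\nu_r|\dd\Sigma=\int\sum_{w\in\partial E_\theta}w^2\varphi(w,\theta)\dd\sigma\qquad(\varphi\ge0).
\end{equation}
If $f(0)=0$, then $\sum_{w\in\partial E_\theta}f(w)=[f]+2\sum_if(\beta_i)$. Since the total mass of $\Sigma$ is $1+\dI(E)$, we obtain
\begin{equation}\label{eq.identity}
 m\,\dI(E)=m\int(1-|\nu_r|)\dd\Sigma+2m\int\sum_i\beta_i^2\dd\sigma-\langle U\rangle.
\end{equation}

\emph{Step 2: smallness and orthogonality.}
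If $f(1)=0$, then $[f]=\int(\mathbf 1_{E_\theta}-\mathbf 1_{(0,1)})f'$, and for $f=Q$ the integrand is nonnegative. So $|f'|\le C|Q'|$ implies $|\langle f\rangle|\le C\Q$. Applying this to $g^2$, to $g-(w^q-1)/q$ and to $G^q$, Lemma~\ref{lem.calculus}(1) gives
\begin{equation}\label{eq.small}
 \langle g^2\rangle\le4\Q,\qquad|\langle g\rangle|\le3\Q,\qquad\langle G^q\rangle\le5\Q\le10^{-16}\le M^{-q}.
\end{equation}
If $A$ is contained in $(0,1)$ or in $(1,\infty)$, then $(\int_Ag')^2\le\int_A|(g^2)'|$, because the integral of $g'$ over the part of $A$ between $1$ and $w$ is at most $|g(w)|$. Taking $A=E_\theta\setminus(0,1]$ and $A=(0,1)\setminus E_\theta$ shows that $[g]^2\le[g^2]$. Also $-2/3\le[g]\le1/4$. Hence
\[
 F:=[g]-\langle g\rangle
\]
satisfies the hypotheses of Lemma~\ref{lem.poisson}. Let $\Delta\phi=F$.

Since $\Psi$ is Lipschitz, the minimality of $y=0$ gives
\[
 0=\frac1{n\omega_n}\int_E\nabla\Psi\dd x=\int\theta\int_{E_\theta}w^2\psi'\dd w\dd\sigma=\int\theta F\dd\sigma.
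\]
Thus $F$ contains only spherical harmonics of degree at least two, whose eigenvalues are at least $2n$. Altogether,
\begin{equation}\label{eq.phi}
 \|\nabla\phi\|_\infty\le\frac17,\qquad\|\nabla\phi\|_2^2\le\frac{\|F\|_2^2}{2n}.
\end{equation}

\emph{Step 3: the tilt in $\{w<b\}$.}
On the ball $\{w<b\}$ consider
\[
 Y:=3w\gamma(w)\nabla\phi(\theta),\qquad k:=6\gamma(w)|\nabla\phi(\theta)|^2,
\]
where $\nabla\phi$ is the gradient on the sphere. By~\eqref{eq.phi}, $k\le24/49<1/2$. Since $w^2\gamma\le1$, we have $|Y|^2\le\frac32k\le1-(1-k)^2$. As $Y$ is orthogonal to $\theta$, the Cauchy--Schwarz inequality gives $Y\cdot\nu+(1-k)|\nu_r|\le1$, that is,
\[
 1-|\nu_r|\ge Y\cdot\nu-k|\nu_r|.
\]
The field $Y$ is of class $W^{1,1}$ in the ball, continuous up to its boundary, and tangent to that boundary. Its divergence is $3w\gamma F/|x|$. Using $r^{m-1}\dd r=\frac2mw\dd w$ for $r=|x|$, the divergence theorem on $E\cap\{w<b\}$ gives
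\[
 \int_{\{w<b\}}Y\cdot\nu\dd\Sigma=\frac6m\int F\int_{E_\theta}g'\dd w\dd\sigma=\frac6m\|F\|_2^2.
\]
Each gap with $\beta_i<b$ satisfies $g'(\alpha_i)+g'(\beta_i)\le8\beta_i^2$. Apart from the endpoints of these gaps, $\partial E_\theta$ has at most one point in $(0,b)$, and $g'\le1$ there. By~\eqref{eq.area} and~\eqref{eq.phi},
\[
 \int_{\{w<b\}}k|\nu_r|\dd\Sigma
 \le\int6|\nabla\phi|^2\Bigl(1+8\sum_{\beta_i<b}\beta_i^2\Bigr)\dd\sigma
 \le\frac3n\|F\|_2^2+\int\sum_{\beta_i<b}\beta_i^2\dd\sigma.
\]
Combining the last three displays,
\begin{equation}\label{eq.inner}
 m\int_{\{w<b\}}(1-|\nu_r|)\dd\Sigma\ge3\|F\|_2^2-m\int\sum_{\beta_i<b}\beta_i^2\dd\sigma.
\end{equation}

\emph{Step 4: the tilt in $\{w>b\}$.}
The map $\Phi(x)=G(w)^{2/m}\theta$ is a diffeomorphism from $\{w>b\}$ onto $\R^n\setminus\{0\}$. The set $\tilde E=\Phi(E\cap\{w>b\})$ has volume $\omega_n\langle G^q\rangle$, and its boundary lies in $\Phi(\partial E\cap\{w>b\})\cup\{0\}$. With $\tau=w/G(w)\ge1$, the map $\Phi$ stretches by $\tau^{-2/m}$ in the angular directions and by $\tau^{1-2/m}$ in the radial one. Its tangential Jacobian on $\partial E$ is therefore
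\[
 \tau^{-2}\sqrt{\nu_r^2+\tau^2(1-\nu_r^2)}\le\tau^{-2}|\nu_r|+1-|\nu_r|,
\]
where the inequality is checked by squaring. The isoperimetric inequality for $\tilde E$ and~\eqref{eq.area} now give
\[
 \langle G^q\rangle^{2/q}\le\int_{\{w>b\}}(1-|\nu_r|)\dd\Sigma+\langle G^2\rangle+2\int\sum_iG(\beta_i)^2\dd\sigma.
\]
By~\eqref{eq.small}, the left-hand side is at least $M^{2/m}\langle G^q\rangle$. Since $m(M^{2/m}G^q-G^2)=2G^2\ell(MG)$, we conclude that
\begin{equation}\label{eq.outer}
 m\int_{\{w>b\}}(1-|\nu_r|)\dd\Sigma\ge\bigl\langle2G^2\ell(MG)\bigr\rangle-2m\int\sum_iG(\beta_i)^2\dd\sigma.
\end{equation}

\emph{Step 5: conclusion.}
Let $R(\theta):=m\sum_i\min\{\beta_i,b\}^2$. We insert~\eqref{eq.inner} and~\eqref{eq.outer} into~\eqref{eq.identity} and use $2\beta^2-\beta^2\mathbf 1_{\{\beta<b\}}-2G(\beta)^2\ge\min\{\beta,b\}^2$. This gives
\begin{equation}\label{eq.total}
 m\,\dI(E)\ge\frac\Q{18}-3\langle g\rangle^2+\int\bigl(3[g]^2+R-[W]\bigr)\dd\sigma.
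\end{equation}
We claim that the integrand is nonnegative. Let $W_0(w)=W(\min\{w,b\})$ and $D=g(w_*)-[g]\ge0$. Since $g(w_*)=1/4$ when $w_*>b$, Lemma~\ref{lem.calculus}(4) gives
\[
 [W]\le[W_0]+\tfrac1{32}\mathbf 1_{\{w_*>b\}}\le[W_0]+\tfrac12g(w_*)^2.
\]
By item (2), and by item (3) integrated over each gap,
\[
 [W_0]=W_0(w_*)+\sum_i\bigl(W_0(\alpha_i)-W_0(\beta_i)\bigr)\le\tfrac52g(w_*)^2+R-\tfrac32D.
\]
As $g(w_*)\le1/4$, it follows that
\[
 [W]-R\le3g(w_*)^2-6g(w_*)D\le3\bigl(g(w_*)-D\bigr)^2=3[g]^2,
\]
which is the claim. By~\eqref{eq.small} and~\eqref{eq.total}, $m\,\dI(E)\ge\Q/18-27\Q^2\ge\Q/20$.
\end{proof}

\section{Removing the smallness assumption}

The threshold in Proposition~\ref{prop.local} does not depend on $n$. It is therefore enough to deform a given set until it meets that threshold, without increasing its perimeter. We do this by polarization. If $P$ is a half-space and $E'$ is the reflection of $E$ across $\partial P$, set
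\[
 E^P:=(E\cap E')\cup\bigl((E\cup E')\cap P\bigr).
\]
We use two classical facts~\cite{BS,VS}. First, $|E^P|=|E|$ and $\Per(E^P)\le\Per(E)$. Second, for every set $E$ of finite measure there are half-spaces $P_j$ such that the sets $E_0=E$, $E_{j+1}=E_j^{P_j}$ converge in $L^1$ to a ball.

\begin{proof}[Proof of Theorem~\ref{thm.iso}]
For $n=2,3$ the statement follows from~\eqref{eq.FiMP}. Let $n\ge4$. By approximation and scaling, we may take $E$ bounded with $|E|=\omega_n$. If $\Q(E)\le10^{-17}$, then~\eqref{eq.AQ} and Proposition~\ref{prop.local} give
\begin{equation}\label{eq.440}
 \A(E)^2\le440\,n\,\dI(E).
\end{equation}

Suppose that $\Q(E)>10^{-17}$. Since $\Q(E_j)\to0$, there is $j$ with $\Q(E_j)>10^{-17}\ge\Q(E_{j+1})$. As $P$ runs through the translates of $P_j$, the set $E_j^P$ varies continuously in $L^1$. It equals $E_{j+1}$ for $P=P_j$, and it equals $E_j$ once $P$ contains the bounded set $E_j$. Hence $\Q(E_j^P)=10^{-17}$ for some $P$. Proposition~\ref{prop.local} gives
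\[
 10^{-17}\le20\,n\,\dI(E_j^P)\le20\,n\,\dI(E),
\]
and therefore $\A(E)^2\le4\le8\cdot10^{18}\,n\,\dI(E)$.
\end{proof}

\section{Final comments}

\subsection{Optimality}\label{sec.optimal}
Consider the Euclidean norm, and let $\Omega$ be the union of two distant balls of equal radius. Then
\[
 \A(\Omega)=1,\qquad\dI(\Omega)=2^{1/n}-1\le\frac1n,\qquad d_{\rm FK}(\Omega)=\frac{\log2}n\quad\text{for every }p.
\]
So the factor $n$ is necessary in Theorem~\ref{thm.iso} and in Theorem~\ref{thm.general}. Moreover $\omega_n^{2/n}\sim2\pi e/n$ and $\lambda_1(B_1)\sim n^2/4$, so $\delta_{\rm FK}(\Omega)\to\pi e\log2$ as $n\to\infty$. The best constant in~\eqref{eq.BDV} thus stays between two positive absolute constants.

The same order is seen arbitrarily close to the ball. Let $L=\operatorname{diag}(e^\varepsilon,e^{-\varepsilon},1,\dots,1)$. By the Brunn--Minkowski inequality the concentric ball is optimal for $\A(LB_1)$, and hence
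\[
 \A(LB_1)=n\varepsilon\int|\theta_1^2-\theta_2^2|\dd\sigma+o(\varepsilon)=\frac4\pi\,\varepsilon+o(\varepsilon)
 \qquad\text{as }\varepsilon\downarrow0.
\]
Composing a radial function with $L^{-1}$ multiplies its $p$-energy by $\int|L^{-1}\theta|^p\dd\sigma=1+O(\varepsilon^2)$. This recovers the known optimality of the exponent $2$. For $p=2$ the factor is $1+(2\cosh2\varepsilon-2)/n$, so both $d_{\rm FK}$ and $d_{\rm SV}$ are at most $(2+o(1))\varepsilon^2/n$. In particular, linear growth in $n$ is also optimal for the classical Saint-Venant inequality.

\subsection{Other eigenvalues}
Since our constants do not depend on $p$, they pass to the limit $p\downarrow1$. Let $h_1(\Omega)$ be the Cheeger constant, defined as the infimum of $\int|\nabla v|/\int|v|$ over nonzero $v\in C_c^\infty(\Omega)$. In the Euclidean case, $\limsup_{p\downarrow1}\lambda_{p,H}(\Omega)\le h_1(\Omega)$ and $\lambda_{p,H}(B_r)\ge(n/(pr))^p\to h_1(B_r)$. Theorem~\ref{thm.general} thus gives
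\[
 \A(\Omega)^2\le10^{20}\,n\log\frac{h_1(\Omega)}{h_1(B_\Omega)}.
\]

Next, let $\mu_r(\Omega)$ be the infimum of $\|\nabla v\|_2^2/\|v\|_r^2$ over $W^{1,2}_0(\Omega)\setminus\{0\}$, where $1\le r<2n/(n-2)$. The Kohler--Jobin inequality, in the form proved by Brasco~\cite{Br}, states that balls minimize $\mu_rT^\alpha$, where $T$ is the classical torsional rigidity and $\alpha=(2/n+2/r-1)/(1+2/n)$. Combined with Theorem~\ref{thm.general}, it yields
\[
 \A(\Omega)^2\le\frac{10^{20}\,n}{2\alpha}\log\frac{\mu_r(\Omega)}{\mu_r(B_\Omega)}.
\]
This is an explicit version of the estimate in~\cite[Section~5.1]{GMR}. For $r=2$ the constant is of order $n^2$ rather than $n$, which is why the eigenvalue is treated directly in Proposition~\ref{prop.weight}.

\subsection{Remaining questions}
The size of our numerical constant comes almost entirely from the threshold in Proposition~\ref{prop.local}, as~\eqref{eq.440} shows, and we expect the true value to be far smaller. We also make no claim that $n^{17}$ is the right order for general norms. By Theorem~\ref{thm.transfer}, progress on either point for the perimeter carries over to the eigenvalue and the torsion, for all $p$ at once.

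\end{document}
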